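\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Fr}{\mathbf{F}_2}
\newcommand{\words}{2^{<\omega}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}{Question}

\begin{document}

\title[Minimal subshifts and almost periodic functions]{Minimal Subshifts, Universal Equivalence Relations and Almost Periodic Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every countable nonamenable group $G$, we show that topological conjugacy of free minimal subshifts of $2^G$ is a universal countable Borel equivalence relation. The same holds for every finitely generated solvable or linear group that is not virtually nilpotent. This solves a problem of Gao, Jackson and Seward for all of these groups.

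If $G$ is nonamenable and residually finite, then Toeplitz subshifts already give a universal relation. They also do so over a certain finitely generated metabelian group. This answers negatively the question of Sabok and Tsankov whether conjugacy of Toeplitz subshifts is hyperfinite over every residually finite amenable group.

The subshifts are sums along almost periodic functions $f\colon G\to\words\cup\{\bot\}$ whose level sets are arranged in $G$ like the nodes of the binary tree.
\end{abstract}

\maketitle

\section{Introduction}

Clemens \cite{Cl09} proved that classifying $\Z$-subshifts is as hard as any Borel classification problem with countable classes. Recall that for a countable group $G$ and a finite alphabet $A$, a \emph{subshift} is a nonempty closed shift-invariant subset of $A^G$. Two subshifts are \emph{conjugate} if there is an equivariant homeomorphism between them. By the Curtis--Hedlund--Lyndon theorem such a map is given by a local rule, and so conjugacy is a countable Borel equivalence relation.

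\begin{definition}
A countable Borel equivalence relation is \emph{universal} if every countable Borel equivalence relation is Borel reducible to it.
\end{definition}

\noindent The standard example is the orbit relation of the free group $\Fr$ on $2^{\Fr}$ \cite{DJK}. A universal relation is neither hyperfinite nor treeable.

A subshift is \emph{minimal} if all of its orbits are dense, and \emph{free} if all of its points have trivial stabilizer. Clemens's subshifts are far from minimal. Gao, Jackson and Seward showed that every countably infinite group has free minimal subshifts, and began the study of their classification.

\begin{theorem}[Gao, Jackson and Seward \cite{GJS}]
Let $G$ be a countably infinite group.
\begin{enumerate}
\item Conjugacy of free minimal subshifts of $2^G$ is not smooth.
\item If $G$ is locally finite, conjugacy of subshifts of $2^G$ is hyperfinite.
\item If $G$ is not locally finite, conjugacy of subshifts of $2^G$ is universal.
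\end{enumerate}
\end{theorem}

They asked for the exact complexity of conjugacy of free minimal subshifts \cite[Problem 9.4.11]{GJS}. Sabok and Tsankov \cite[Theorem 1.2]{ST} gave a partial answer: if $G$ is residually finite and nonamenable, then the relation is not hyperfinite, even on Toeplitz subshifts. For $G=\Z$, conjugacy of Toeplitz subshifts is not smooth \cite{Th13}, and there are upper bounds for special classes of them \cite{ST,Kaya}. We know of no group for which the literature shows conjugacy of minimal subshifts to be universal.

Our main theorem determines the complexity for all nonamenable groups and for many amenable ones. A \emph{subquotient} of $G$ is a quotient of a subgroup of $G$.

\begin{theorem}\label{thm:main}
Let $G$ be a countable group. Suppose that $G$ is nonamenable, or that $G$ has a finitely generated solvable subquotient which is not virtually nilpotent. Then conjugacy of free minimal subshifts of $2^G$ is a universal countable Borel equivalence relation.
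\end{theorem}

\noindent The second alternative covers the lamplighter groups, the Baumslag--Solitar groups $BS(1,n)$ for $n\geq2$, and the polycyclic groups of exponential growth. It also covers Thompson's group $F$, which contains $\Z\wr\Z$. By the Tits alternative \cite{Tits}, a finitely generated linear group is virtually solvable or contains $\Fr$, so we get the following.

\begin{corollary}
If $G$ is a finitely generated linear group which is not virtually nilpotent, then conjugacy of free minimal subshifts of $2^G$ is universal.
\end{corollary}

For some groups we can carry out the whole construction among Toeplitz subshifts.

\begin{theorem}\label{thm:toeplitz}
Conjugacy of free Toeplitz subshifts of $2^G$ is universal in each of the following cases:
\begin{enumerate}
\item $G$ is countable, residually finite and nonamenable;
\item $G=((\Z/2\Z)\wr\Z^3)\times\Z^3$.
\end{enumerate}
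\end{theorem}

\noindent Part (1) replaces the lower bound of Sabok and Tsankov by the exact complexity. In \cite[Question 1.3]{ST} they asked whether conjugacy of Toeplitz subshifts is hyperfinite for $\Z$, and whether it is hyperfinite for an arbitrary residually finite amenable group. Part (2) gives a negative answer to the second question. Our method needs a subgroup of exponential growth, so it says nothing about $\Z$, and it does not settle the problem of Gao, Jackson and Seward for every group.

The construction adapts an idea of Gonzalez, Harrison-Trainor and Ho \cite{GHH}. To obtain linear orders of Scott complexity $\Sigma_{\lambda+1}$, they form sums $\sum_{n\in\Z}(1+L_{f(n)}+1+K)$ along an almost periodic function $f$ with infinite range, such as a shifted $p$-adic valuation. Such a sum holds infinitely many different blocks and still repeats itself at every scale. The delimiters $K$ allow one to move from block to block, and once a single parameter is named, each block can be recovered. We use these features to store an element $x\in2^{\Fr}$ in a minimal subshift.

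Two changes are needed. First, our $f$ takes its values in the binary tree, and each occurrence of a node has occurrences of both children nearby. This lets a local rule turn the sum storing $x$ into the sum storing a translate of $x$. Second, a conjugacy is under no obligation to respect delimiters or parameters. We therefore build the parameter into the subshift, as a pair of points differing in one coordinate, and show that there are only countably many places to which a conjugacy can send it. The general plan of coding a whole orbit so that generators act by simple recodings is familiar from other universality proofs, including \cite{Cl09}. Other borrowed tools are credited where they are used.

\begin{notation}
All groups are countable. The shift is $(gp)(h)=p(g^{-1}h)$. A map $\phi$ between subshifts is a \emph{local rule} with finite \emph{window} $W\subseteq G$ if $\phi(p)(g)$ is a fixed function of $(p(gh))_{h\in W}$. A set $R\subseteq G$ is \emph{syndetic} if there is a finite $F\subseteq G$ such that $R$ meets $gF$ for every $g$. We write $\words$ for the set of finite binary words, $\emptyset$ for the empty word, and $\bot$ for a blank symbol.
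\end{notation}

\section{The construction of minimal subshifts from branching functions}

Here we define the sums and record their basic properties. We first say what almost periodicity means over an arbitrary group.

\begin{definition}
Let $I$ be a countable discrete set. A function $f\colon G\to I$ is \emph{almost periodic} if for each finite $E\subseteq G$ the set $\{g: f(gh)=f(h)\text{ for all }h\in E\}$ is syndetic. It is \emph{Toeplitz} if it is continuous for the profinite topology of $G$. A \emph{Toeplitz subshift} is the orbit closure of a Toeplitz function with finite range.
\end{definition}

Toeplitz functions are almost periodic, and Toeplitz subshifts are minimal. The functions of \cite{GHH} which omit the value $\infty$ are Toeplitz. The input to our construction is a function of the following kind.

\begin{definition}\label{defn:branching}
A function $f\colon G\to\words\cup\{\bot\}$ is a \emph{branching function} if there are finite sets $F,K,P\subseteq G$, with $1\in P=P^{-1}$, such that:
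\begin{enumerate}
\item $f^{-1}(\emptyset)$ meets $gF$ for every $g\in G$;
\item if $f(g)=w\in\words$ and $i\in\{0,1\}$, then $f(gk)=wi$ for some $k\in K$;
\item if $g\neq h$ and $f(g),f(h)\neq\bot$, then $g^{-1}h\notin P^4$;
\item $|P|\geq 40+4\log_2|K|$.
\end{enumerate}
\end{definition}

The first two conditions are the essential ones. They force $K$ to generate a subgroup of exponential growth, and in particular $G$ is infinite. The last two conditions leave enough room to work with a two-letter alphabet. Examples are given in Sections \ref{sec:examples} and \ref{sec:solvable}.

Fix $F,K,P$ as above. We describe branching functions over the finite alphabet
\[ \mathcal A=\{\bot\}\cup(K\times K\times\{0,1,2\}).\]
Let $z\in\mathcal A^G$. If $z(g)=(k_0,k_1,\rho)$, we call $gk_i$ the \emph{$i$-child} of $g$, and we call $g$ a \emph{root} if $\rho\neq0$. Let $A_\emptyset(z)$ be the set of roots, and let $A_{wi}(z)$ be the set of $i$-children of elements of $A_w(z)$.

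\begin{definition}
A configuration $z\in\mathcal A^G$ is \emph{wired} if:
\begin{enumerate}
\item every set $gF$ contains a root;
\item the children of non-blank positions are non-blank;
\item $g^{-1}h\notin P^4$ for distinct non-blank positions $g,h$;
\item the sets $A_w(z)$ are pairwise disjoint.
\end{enumerate}
A \emph{skeleton} is a free minimal subshift consisting of wired configurations.
\end{definition}

Whether $g\in A_w(z)$ depends on finitely many coordinates of $z$. Thus the wired configurations form a closed invariant set. For wired $z$, let $f_z(g)=w$ if $g\in A_w(z)$, and let $f_z(g)=\bot$ if there is no such $w$. This is a branching function, and $f_z(g)=f_{g^{-1}z}(1)$.

Let $Z$ be a skeleton. It has no isolated points, since it is infinite and minimal. The map $z\mapsto f_z(1)$ is locally constant away from the boundary of the open set $\{z\in Z: f_z(1)\neq\bot\}$. Call $z\in Z$ \emph{regular} if its orbit misses this boundary. The regular points form an invariant comeager set, and by minimality $f_z$ is almost periodic when $z$ is regular. These points play the role of the non-integer shifts of the $p$-adic valuation in \cite{GHH}.

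\begin{definition}
Let $z_0\in Z$ be regular, with a root at $1$. A \emph{switch} at $z_0$ is a continuous function $t\colon Z\setminus\{z_0\}\to\{0,1\}$ which takes both values in every neighborhood of $z_0$, and which vanishes at every $z$ that does not have a root at $1$.
\end{definition}

\begin{definition}
Let $c$ be a function from $\words\cup\{\bot\}$ to a finite set. The \emph{sum} $\Sigma(c)$ is the closure of the set of configurations
\[ g\mapsto\big(z(g),\,c(f_z(g))\big),\qquad z\in Z\text{ regular}.\]
If $t$ is a switch at $z_0$, the \emph{pointed sum} $\Sigma(c,t)$ is the closure of the set of configurations
\begin{equation}\label{eq:sum}
g\mapsto\big(z(g),\,c(f_z(g)),\,t(g^{-1}z)\big),\qquad z\in Z\setminus Gz_0\text{ regular}.
\end{equation}
A point of either sum \emph{lies over} $z$ if its first layer is $z$.
\end{definition}

\begin{lemma}\label{lem:sum}
Both $\Sigma(c)$ and $\Sigma(c,t)$ are free minimal subshifts, and they are Toeplitz if $Z$ is. Moreover, if $p\in\Sigma(c,t)$ lies over $z$, then:
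\begin{enumerate}
\item if $z$ is regular, the second entry of $p(g)$ is $c(f_z(g))$;
\item if $g^{-1}z\neq z_0$, the third entry of $p(g)$ is $t(g^{-1}z)$;
\item if $z(g)=\bot$, then $p(g)=(\bot,c(\bot),0)$.
\end{enumerate}
Exactly two points of $\Sigma(c,t)$ lie over $z_0$, and they differ only in the third entry at $1$.
\end{lemma}

\begin{proof}
Items (1) and (2) hold because the entry in question is a continuous function of $z$ at the given point. Item (3) is a closed condition satisfied by the configurations \eqref{eq:sum}. Since $Z$ is free, (1) and (2) determine a point over $z_0$ except for the third entry at $1$. Both values of this entry occur, because $t$ takes both values on open sets arbitrarily close to $z_0$.

By (1) and (2), the configuration \eqref{eq:sum} is the only point over its $z$. Any subshift of $\Sigma(c,t)$ projects onto $Z$, so it contains all of these configurations. Thus $\Sigma(c,t)$ is minimal. It is free because $Z$ is.

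If $Z$ is Toeplitz, its Toeplitz points are comeager (see \cite[Lemma 2.2]{ST}, where the size of the alphabet plays no role). Choose a regular Toeplitz point $z\notin Gz_0$. Then $g\mapsto g^{-1}z$ is continuous for the profinite topology, and hence so is \eqref{eq:sum}. The arguments for $\Sigma(c)$ are the same.
\end{proof}

\section{Useful Results about Subshifts}

In this section $G$ is infinite. We will twice use the following form of the Lov\'asz Local Lemma. Its use to produce free subshifts is due to Aubrun, Barbieri and Thomass\'e \cite{ABT}.

\begin{lemma}\label{lem:lll}
For every $a\geq1$ there is an integer $C\geq1$ with the following property. Let $(\xi(g))_{g\in G}$ be independent random variables with finite ranges. For $n\geq1$, let $T_n\subseteq G$ have at most $aCn$ elements, and let $\mathcal E_{n,g}$ be an event of probability at most $2^{-Cn}$ depending only on the variables in $gT_n$. Then some outcome avoids all of the events $\mathcal E_{n,g}$.
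\end{lemma}

\begin{proof}
Give $\mathcal E_{n,g}$ the weight $x_n=2^{-Cn/2}$, where $C\geq2$. For each $m$, it shares a variable with at most $a^2C^2nm$ of the events $\mathcal E_{m,h}$. Since $1-x\geq4^{-x}$ on $[0,1/2]$, for large $C$ we have
\[ x_n\prod_{m\geq1}(1-x_m)^{a^2C^2nm}\geq x_n\,2^{-2a^2C^2n\sum_m m2^{-Cm/2}}\geq 2^{-Cn}.\]
By the general Local Lemma \cite[Lemma 5.1.1]{AS}, any finitely many of the events can be avoided. Compactness finishes the proof.
\end{proof}

\begin{lemma}\label{lem:skeleton}
If $G$ has a branching function $f$, then it has a skeleton with the same $F,K,P$. If $G$ is residually finite and $f$ is Toeplitz, the skeleton can be taken to be Toeplitz.
\end{lemma}

\begin{proof}
Let $R=f^{-1}(\emptyset)$ and fix an ordering of $K$. Suppose that $\rho\colon G\to\{0,1,2\}$ is nonzero exactly on $R$. If $f(g)=\bot$, put $z(g)=\bot$. If $f(g)=w$, put $z(g)=(k_0,k_1,\rho(g))$, where $k_i$ is the first element of $K$ with $f(gk_i)=wi$. Then $A_w(z)\subseteq f^{-1}(w)$, so $z$ is wired. It is enough to choose $\rho$ so that the orbit closure of $z$ is free, since we can then pass to a minimal subshift.

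List $G\setminus\{1\}$ as $s_1,s_2,\ldots$ and take $C$ from Lemma \ref{lem:lll} with $a=2|F|$. For each $n$, choose $h_1,\ldots,h_{Cn}$ so that the sets $h_jF\cup s_nh_jF$ are pairwise disjoint, and let $T_n$ be their union. Choose $\rho(g)\in\{1,2\}$ independently and uniformly for $g\in R$. Let $\mathcal E_{n,g}$ be the event that $\rho(gh)=\rho(gs_nh)$ for all $h\in\bigcup_jh_jF$. Each $gh_jF$ meets $R$, so each $j$ imposes an independent condition of probability at most $1/2$. Hence some $\rho$ avoids all of these events. Every $z'$ in the orbit closure of $z$ then has $z'(h)\neq z'(s_nh)$ for some $h\in T_n$, so $s_n$ does not fix $z'$.

In the Toeplitz case we use the parity of a valuation instead. Choose normal subgroups $H_0\supsetneq H_1\supsetneq\cdots$ of finite index, with trivial intersection, such that $R$ contains a coset $g_0H_0$. Let $\widehat G=\varprojlim G/H_n$, and choose $y\in\widehat G\setminus G$ congruent to $g_0$ modulo $H_0$. Put $\rho(g)=2$ if $g\in g_0H_0$ and the largest $n$ with $g\equiv y\pmod{H_n}$ is even. Put $\rho(g)=1$ on the rest of $R$. Then $z$ is Toeplitz.

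Let $z'=\lim_i h_iz$, where we may assume that $h_i\to h$ in $\widehat G$. Let $E$ be the set of positions where $z'$ has $\rho$-entry $2$. Apart from at most one position, $E$ is given by the same rule with $hy$ in place of $y$. So $hy$ is the unique point of $\widehat G$ at which both $E$ and $G\setminus E$ accumulate. If $sz'=z'$, then $shy=hy$, and so $s=1$.
\end{proof}

The next lemma says that a minimal subshift cannot be prescribed freely on a syndetic set. For $\Z$ see \cite{KLMPR}. The argument is that of Bernshteyn's proof of Bernoulli disjointness \cite{Be20}.

\begin{lemma}\label{lem:interpolation}
Let $Y\subseteq2^G$ be a minimal subshift and let $R\subseteq G$ be syndetic. Then there are a finite $E\subseteq R$ and a function $E\to\{0,1\}$ which extends to no point of $Y$.
\end{lemma}

\begin{proof}
Let $F'$ witness that $R$ is syndetic, and take $C$ from Lemma \ref{lem:lll} with $a=|F'|$. Let $T$ be a union of $C$ disjoint left translates of $F'$, so that each $gT$ contains at least $C$ points of $R$. Fix $y\in Y$ and choose $\xi\colon R\to\{0,1\}$ uniformly at random. For each $g$, the event that $\xi(gh)=y(h)$ for all $h\in T\cap g^{-1}R$ has probability at most $2^{-C}$. So some $\xi$ avoids all of these events. No extension of this $\xi$ contains a translate of the pattern $y|_T$, whereas every point of $Y$ does. By compactness, some finite restriction of $\xi$ has no extension in $Y$.
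\end{proof}

Finally, configurations with separated support can be written with two letters.

\begin{lemma}\label{lem:binary}
Let $1\in P=P^{-1}\subseteq G$ be finite with $N=|P|\geq40$. Let $\mathcal B$ be an alphabet with one blank symbol and at most $2^{N/2}$ other symbols. Let $X\subseteq\mathcal B^G$ consist of the configurations in which distinct non-blank positions $g,h$ satisfy $g^{-1}h\notin P^4$. Then $X$ is conjugate to a subshift of $2^G$.
\end{lemma}

\begin{proof}
Consider the $2^{N-1}$ sets $Q$ with $1\in Q\subseteq P$. If $gQ=Q$ with $g\neq1$, then $g\in P$ and $Q$ is a union of cosets $\langle g\rangle q$ contained in $P$. So at most $N2^{N/2}$ of the sets have a nontrivial stabilizer. Each set has at most $N$ left translates containing $1$. Since $(2^{N-1}-N2^{N/2})/N\geq2^{N/2}$, we can assign a set $Q_b$ to each non-blank symbol $b$ so that $gQ_b$ determines both $g$ and $b$.

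Send $p\in X$ to the indicator function of $\bigcup gQ_{p(g)}$, the union being over the non-blank positions. This is a local rule. Two elements $u,u'$ of the union come from the same $g$ if and only if $u^{-1}u'\in P^2$. Hence the rule is injective.
\end{proof}

\section{Verification of the Construction}

We now show that one branching function is enough for universality.

\begin{theorem}\label{thm:reduction}
Suppose that $G$ has a branching function. Then there is a Borel map $x\mapsto X_x$ from $2^{\Fr}$ to the free minimal subshifts of $2^G$ such that $X_x$ and $X_{x'}$ are conjugate if and only if $x'\in\Fr x$. If $G$ is residually finite and the branching function is Toeplitz, then the $X_x$ can be taken to be Toeplitz.
\end{theorem}

\begin{proof}
Take a skeleton $Z$ from Lemma \ref{lem:skeleton}. Fix a regular $z_0\in Z$ with a root at $1$, and write $f=f_{z_0}$. For $n\in\N$, let $r_n$ be the word $0^n1$ and choose $h_n\in G$ with $f(h_n)=r_n$. The $h_n$ are the positions at which we will test a conjugacy.

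Let $a,b$ be free generators of $\Fr$, let $e$ be its identity, and let $\Lambda=\{e,a,a^{-1},b,b^{-1}\}$. For a word $w\in\Lambda^{<\omega}$, let $\bar w\in\Fr$ be the product of its letters from left to right. Given an injection $\beta_w\colon\Lambda\to\{0,1\}^3$ for each $w\in\Lambda^{<\omega}$, define an injection $\sigma\colon\Lambda^{<\omega}\to\words$ by
\[ \sigma(\emptyset)=\emptyset,\qquad \sigma(ws)=\sigma(w)\beta_w(s).\]
For an infinite $J\subseteq\N$, information about $x$ will be stored on the words in
\[ \mathcal U=\{r_n\sigma(w): n\in J,\ w\in\Lambda^{<\omega}\}.\]
We first limit how much of $\mathcal U$ can be seen from the translates of the test positions.

\begin{claim}\label{claim:select}
We can choose $J$ and the $\beta_w$ so that for each $k,g\in G$, one of the following holds for all but finitely many $n\in J$:
\begin{enumerate}
\item[(a)] $f(kh_ng)$ is a fixed word;
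\item[(b)] $f(kh_ng)\notin\mathcal U$;
\item[(c)] $f(kh_ng)=r_n\sigma(w)$ for a fixed $w$.
\end{enumerate}
\end{claim}

\begin{proof}
List the pairs as $(k_l,g_l)$, $l\in\N$. If $f(k_lh_ng_l)$ is a word containing a $1$, write it uniquely as $r_{m_l(n)}u_l(n)$. Otherwise leave $m_l(n)$ and $u_l(n)$ undefined. A diagonal argument gives an infinite set of indices $n$ along which each $l$ is eventually of one of the following types:
\begin{enumerate}
\item $m_l$ and $u_l$ are undefined;
\item $m_l$ and $u_l$ are constant;
\item $m_l(n)=n$ and $u_l$ is constant;
\item $m_l(n)\neq n$ and $m_l(n)\to\infty$;
\item $|u_l(n)|\to\infty$.
\end{enumerate}
Choose $n_0<n_1<\cdots$ from this set recursively. We may make them increase so quickly that for all $l\leq j$, the index $n_j$ is past the finitely many exceptions for $l$, and:
\begin{itemize}
\item if $l$ has type (4) and $j\geq1$, then $n_{j-1}<m_l(n_j)<n_{j+1}$;
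\item if $l$ has type (5), then $|u_l(n_j)|\geq3j+30$.
\end{itemize}
Let $J=\{n_j:j\in\N\}$.

Now choose the injections $\beta_w$ independently and uniformly. A word of length $3i$ is in the range of $\sigma$ with probability $(5/8)^i$, and words of other lengths never are. Since
\[ \sum_{j\geq0}(j+1)(5/8)^{j+10}<1,\]
there is a choice for which the range of $\sigma$ contains no $u_l(n_j)$ with $l\leq j$ and $l$ of type (5).

Types (1) and (5) now give (b). So does type (4), since eventually $m_l(n_j)\notin J$. Type (2) gives (a), and type (3) gives (b) or (c).
\end{proof}

Define the \emph{delimiter} function $d$ by $d(r_n\sigma(w))=\beta_w$ on $\mathcal U$ and $d=\bot$ elsewhere. Let $Y=\Sigma(d)$. Next we choose a switch which no point of $Y$ can imitate.

\begin{claim}\label{claim:switch}
There is a switch $t$ at $z_0$ with the following property. For every clopen $W\subseteq Y$, every neighborhood $V$ of $z_0$ and every $y\in Y$, there is $g\neq1$ such that
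\[ g^{-1}z_0\in V\quad\text{and}\quad t(g^{-1}z_0)\neq\ind_W(g^{-1}y).\]
\end{claim}

\begin{proof}
Let $W_0,W_1,\ldots$ list the clopen subsets of $Y$, each infinitely often. We build clopen sets $V_0\supseteq V_1\supseteq\cdots$ with intersection $\{z_0\}$. Let $V_0$ be the set of $z\in Z$ with a root at $1$, and put $t=0$ outside $V_0$.

Given $V_n$, the set $R=\{g\neq1:g^{-1}z_0\in V_n\}$ is syndetic. Indeed $Z$ is minimal, and a syndetic subset of an infinite group stays syndetic when one point is removed. The functions $g\mapsto\ind_{W_n}(g^{-1}y)$, for $y\in Y$, form a minimal subshift. By Lemma \ref{lem:interpolation}, there are a finite $E\subseteq R$ and $\xi\colon E\to\{0,1\}$ which none of them extends. By freeness, the points $g^{-1}z_0$ for $g\in E$ are distinct from each other and from $z_0$. Let $V_{n+1}\subseteq V_n$ be a clopen neighborhood of $z_0$, of diameter at most $2^{-n}$, which omits them. Define $t$ continuously on $V_n\setminus V_{n+1}$ so that $t(g^{-1}z_0)=\xi(g)$ for $g\in E$.

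The resulting $t$ has the stated property. Taking $W=\emptyset$ and $W=Y$ shows that it is a switch.
\end{proof}

The $h_n$ are distinct, so for given $k,g$ we have $kh_ng=1$ for at most one $n$. By another diagonal argument, choose an infinite $J'\subseteq J$ such that for all $k,g\in G$ the triple
\begin{equation}\label{eq:stable}
\Big(z_0(kh_ng),\ d(f(kh_ng)),\ t\big((kh_ng)^{-1}z_0\big)\Big)
\end{equation}
is eventually constant for $n\in J'$. Let $(\Theta_n)_{n\in J'}$ list the clopen subsets of $2^{\Fr}$, each infinitely often, and put $\Theta_n=\emptyset$ for $n\in J\setminus J'$. For $x\in2^{\Fr}$, define the \emph{data} function by
\[ c_x(r_n\sigma(w))=\ind_{\Theta_n}(\bar wx)\text{ on }\mathcal U,\qquad c_x=0\text{ elsewhere}.\]
Finally, let
\[ X_x=\Sigma\big((d,c_x),t\big).\]
A point of $X_x$ has four layers: skeleton, delimiter, data and switch. Let $\pi\colon X_x\to Y$ be the projection to the first two. Let $p_x^0$ and $p_x^1$ be the two points over $z_0$, where $p_x^i$ has switch entry $i$ at $1$.

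By Lemma \ref{lem:sum}, $X_x$ is free and minimal, and Toeplitz if $Z$ is. It is the orbit closure of $p_x^0$, which depends continuously on $x$, so $x\mapsto X_x$ is Borel. There are $6720$ injections $\Lambda\to\{0,1\}^3$. So the number of symbols occurring where the skeleton is non-blank is at most
\[ 3|K|^2\cdot6721\cdot4\leq2^{20}|K|^2\leq2^{|P|/2},\]
and only one symbol occurs elsewhere. By Lemma \ref{lem:binary}, a single local rule carries all of the $X_x$ conjugately into $2^G$. We may therefore keep working with the larger alphabet.

Suppose that $p\in X_x$ has delimiter $\beta\neq\bot$ at $g$, and let $s\in\Lambda$. Let $g[s]$ be the position reached from $g$ by passing to a child three times, following the letters of $\beta(s)$. This depends only on the entries of $\pi(p)$ near $g$. If $p$ is one of the configurations \eqref{eq:sum} and $f_z(g)=r_n\sigma(w)$, then $f_z(g[s])=r_n\sigma(ws)$.

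\begin{claim}\label{claim:forward}
If $x'\in\Fr x$, then $X_x$ and $X_{x'}$ are conjugate.
\end{claim}

\begin{proof}
For $s\in\Lambda$, let $\Phi_s$ be the local rule which, at each $g$ with a non-blank delimiter, replaces the data entry by the data entry at $g[s]$. Since
\[ c_x(r_n\sigma(ws))=\ind_{\Theta_n}(\bar wsx)=c_{sx}(r_n\sigma(w)),\]
it sends each configuration \eqref{eq:sum} of $X_x$ to the configuration of $X_{sx}$ over the same $z$. These are dense, so $\Phi_s\colon X_x\to X_{sx}$ is a conjugacy with inverse $\Phi_{s^{-1}}$.
\end{proof}

For the converse, we first locate the image of the base point.

\begin{claim}\label{claim:pin}
If $\phi\colon X_{x'}\to X_x$ is a conjugacy, then $\phi(p_{x'}^0)$ lies over a point of $Gz_0$.
\end{claim}

\begin{proof}
Let $q^i=\phi(p_{x'}^i)$. As $\phi$ is an injective local rule, $q^0$ and $q^1$ differ at a finite nonempty set of positions. We show that they can differ only in the switch layer.

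Suppose that $\pi(q^0)\neq\pi(q^1)$. Choose a clopen $W\subseteq Y$ containing $\pi(q^1)$ but not $\pi(q^0)$. Consider the set of $p\in X_{x'}$ whose switch entry at $1$ equals $\ind_W(\pi\phi(p))$. It is open and contains both points over $z_0$. By compactness it contains all points over some neighborhood $V$ of $z_0$. Applying this to $p=g^{-1}p_{x'}^0$ gives
\[ t(g^{-1}z_0)=\ind_W(g^{-1}\pi(q^0))\]
whenever $g\neq1$ and $g^{-1}z_0\in V$. This contradicts Claim \ref{claim:switch}. So $\pi(q^0)=\pi(q^1)$.

Now let $p\in X_x$. Where the delimiter of $p$ is blank, its data entry is $0$. Where the delimiter is non-blank, the positions $g,\ g[e],\ g[e][e],\ldots$ are all defined, are pairwise distinct, and carry the same data entry. Indeed, this is true of the configurations \eqref{eq:sum}, and for each finite number of steps it is a local condition. So if $q^0$ and $q^1$ had different data entries at one position, they would have different data entries at infinitely many.

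Thus $q^0$ and $q^1$ lie over the same $z$ and have different switch entries at some $g$. By Lemma \ref{lem:sum}(2), $z=gz_0$.
\end{proof}

\begin{claim}\label{claim:backward}
If $X_x$ and $X_{x'}$ are conjugate, then $x'\in\Fr x$.
\end{claim}

\begin{proof}
Let $\phi\colon X_{x'}\to X_x$ be a conjugacy. By Claim \ref{claim:pin}, $\phi(p_{x'}^0)=k^{-1}p_x^i$ for some $k\in G$ and $i\in\{0,1\}$. Let $E$ be a window for $\phi^{-1}$. For $n\in J$, the data entry of $p_{x'}^0$ at $h_n$ is $\ind_{\Theta_n}(x')$. So there is a function $\Psi$, independent of $n$, such that
\[ \ind_{\Theta_n}(x')=\Psi\big((p_x^i(kh_ng))_{g\in E}\big).\]

Fix $g\in E$ and consider large $n\in J'$. By \eqref{eq:stable}, the skeleton, delimiter and switch entries of $p_x^i(kh_ng)$ do not depend on $n$. In cases (a) and (b) of Claim \ref{claim:select}, neither does the data entry. In case (c), the data entry is $\ind_{\Theta_n}(\bar wx)$ for a fixed $w$. Hence there are a finite $B\subseteq\Fr$ and a function $\Psi'$ such that
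\[ \ind_{\Theta_n}(x')=\Psi'\big((\ind_{\Theta_n}(\gamma x))_{\gamma\in B}\big)\]
for all large $n\in J'$. Every clopen set occurs as such a $\Theta_n$. The empty set shows that $\Psi'(0,\ldots,0)=0$. If $x'\notin Bx$, then a clopen set containing $x'$ and missing $Bx$ shows that $\Psi'(0,\ldots,0)=1$. So $x'\in Bx$.
\end{proof}

Claims \ref{claim:forward} and \ref{claim:backward} prove the theorem.
\end{proof}

\section{Examples of branching functions}\label{sec:examples}

It remains to supply branching functions. Toeplitz ones will come from the following observation. Here $\widehat G=\varprojlim G/H_n$ for a decreasing sequence of normal subgroups of finite index with trivial intersection.

\begin{lemma}\label{lem:generic}
Let $\hat f\colon\widehat G\to\words\cup\{\bot\}$ be Baire measurable. Then $g\mapsto\hat f(yg)$ is Toeplitz for comeager many $y\in\widehat G$.
\end{lemma}

\begin{proof}
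The restriction of $\hat f$ to some comeager set $D$ is continuous. For comeager many $y$ we have $yG\subseteq D$.
\end{proof}

Our first family of examples comes from the usual matching proof that nonamenable groups are paradoxical. For the Toeplitz version we use the following theorem of Marks and Unger \cite{MU}. Suppose that in a locally finite Borel graph on a Polish space with a Borel bipartition, every finite subset $E$ of either side has at least $(1+\varepsilon)|E|$ neighbors, for a fixed $\varepsilon>0$. Then the graph has a Borel perfect matching on an invariant comeager Borel set.

\begin{proposition}\label{prop:nonamenable}
Every nonamenable group $G$ has a branching function. If $G$ is also residually finite, it has a Toeplitz branching function.
\end{proposition}

\begin{proof}
By F{\o}lner's criterion there is a finite symmetric $S\ni1$ with $|ES|\geq2|E|$ for every finite $E\subseteq G$. For an integer $M$, let
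\[ P=S^M,\qquad r=\lceil2+4M\log_2|S|\rceil,\qquad K=S^{r+4M}.\]
Since $|P|\geq2^M$ and $\log_2|K|=O(M)$, condition (4) of Definition \ref{defn:branching} holds for large $M$. Fix such an $M$.

Let $N\subseteq G$ be maximal such that $g^{-1}h\notin P^4$ for distinct $g,h\in N$. Then $G=NP^4$, so for finite $E\subseteq G$,
\begin{equation}\label{eq:expand}
|EK\cap N|\geq|ES^r|/|P^4|\geq4|E|.
\end{equation}
Join $(g,i)\in N\times\{0,1,2\}$ to each element of $gK\cap N$. By \eqref{eq:expand} and Hall's theorem, there are injections $\psi_0,\psi_1,\psi_2\colon N\to N$ with disjoint ranges such that $\psi_i(g)\in gK$. Put
\[ A_\emptyset=\psi_2(N),\qquad A_{wi}=\psi_i(A_w)\quad(i=0,1).\]
These are pairwise disjoint subsets of $N$, and $A_\emptyset$ meets every $gP^4K$. The function equal to $w$ on $A_w$ and to $\bot$ elsewhere is a branching function.

If $G$ is residually finite, form $\widehat G$ with $H_0\cap P^4=\{1\}$. Take a maximal subset of $G/H_0$ separated in the above sense by the image of $P^4$, and let $\widehat N\subseteq\widehat G$ be its preimage. For each $y\in\widehat G$, the set $\{g:yg\in\widehat N\}$ can serve as $N$. Form the same bipartite graph on $(\widehat N\times\{0,1,2\})\sqcup\widehat N$. By \eqref{eq:expand}, the theorem of Marks and Unger applies with $\varepsilon=1/3$. So the $\psi_i$, and hence the $A_w$, can be chosen Borel on a comeager union of cosets $yG$. Now apply Lemma \ref{lem:generic}.
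\end{proof}

In an amenable group, the trees growing from different roots have to merge. In the next example one factor records the length of a word, using the $2$-adic valuation in a pattern like that of Robinson's tilings \cite{Rob}. The other factor records the letters.

\begin{proposition}\label{prop:metabelian}
The group $G=((\Z/2\Z)\wr\Z^3)\times\Z^3$ is residually finite and has a Toeplitz branching function.
\end{proposition}

\begin{proof}
Let $L_j$ be the set of integers of $2$-adic valuation $j$. An integer is at distance exactly $2^j$ from $L_{j+1}$ if and only if it is in $L_j$. For $j\geq0$ and $1\leq i\leq2^j$, define subsets of $\Z^3$ by
\begin{align*}
H_{j,i}&=\{n:\operatorname{dist}(n,L_{j+1})=i\}\times L_j\times400\Z,\\
V_{j,i}&=L_{j+1}\times\{n:\operatorname{dist}(n,L_{j+1})=i\}\times(200+400\Z).
\end{align*}
These sets are nonempty, periodic and pairwise disjoint. List them as $C_0,C_1,\ldots$ by writing, for $j=0,1,\ldots$ in turn,
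\[ H_{j,2^j},\ldots,H_{j,1},\ V_{j,2^j},\ldots,V_{j,1}.\]
Let $E=\{(\pm1,0),(0,\pm1)\}\times\{0,200\}$. From every point of $C_k$, a step in $E$ leads to $C_{k+1}$. Choose $\gamma_k\in C_k$ with $\gamma_{k+1}-\gamma_k\in E$, and choose $m_k\geq1$ with $C_k+m_k\Z^3=C_k$. By disjointness,
\begin{equation}\label{eq:discrete}
\gamma_l\notin\gamma_j+m_j\Z^3\quad\text{for }l\neq j.
\end{equation}

Write elements of the wreath product as $(\xi,p)$, where $\xi\colon\Z^3\to\Z/2\Z$ has finite support and $p\in\Z^3$. Right multiplication can move $p$ and toggle the value $\xi(p)$. For a binary word $w=w_1\cdots w_k$, let $D_w$ be the set of $(\xi,p)$ such that
\[ \sum_{q\,\in\,p-\gamma_k+\gamma_j+m_j\Z^3}\xi(q)=w_j\qquad(1\leq j\leq k).\]
Distinct words of the same length give disjoint sets. Starting in $D_w$, move $p$ by $\gamma_{k+1}-\gamma_k$. By \eqref{eq:discrete}, toggling the lamp at the new position changes the $(k+1)$st sum and none of the first $k$. So we can reach both $D_{w0}$ and $D_{w1}$.

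The sets $A_w=D_w\times C_{|w|}$ are pairwise disjoint and $A_\emptyset$ is syndetic. They satisfy condition (2) of Definition \ref{defn:branching} with $|K|\leq2|E|^2=128$. Conditions (3) and (4) hold with $P=\{(0,0,n):|n|\leq40\}$ in the second factor.

Reducing modulo $m$, and summing the lamps over residue classes, maps $G$ onto a finite group. The kernels for $m=n!$ have trivial intersection, and each $A_w$ is a union of cosets of one of them. So the closures of the $A_w$ in the corresponding $\widehat G$ are disjoint clopen sets. By density of $G$, they define a branching function on every coset $yG$. Lemma \ref{lem:generic} finishes the proof.
\end{proof}

The last family needs some arithmetic, and we postpone it to Section \ref{sec:solvable}.

\begin{proposition}\label{prop:solvable}
If $G$ has a finitely generated solvable subquotient which is not virtually nilpotent, then $G$ has a branching function.
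\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:toeplitz}]
Propositions \ref{prop:nonamenable}, \ref{prop:metabelian} and \ref{prop:solvable} provide the branching functions. Theorem \ref{thm:reduction} then reduces the universal relation given by the action of $\Fr$ on $2^{\Fr}$ to the conjugacy relation in question.
\end{proof}

We do not know how far these examples can be extended among amenable groups.

\begin{question}
Does every group containing a free semigroup on two generators have a branching function?
\end{question}

\section{Proof of Proposition \ref{prop:solvable}}\label{sec:solvable}

We use a theorem of Groves \cite{Gro}, in the form proved by Breuillard \cite[Sections 4 and 5]{Br07}. Every finitely generated solvable group which is not virtually nilpotent has a subgroup of finite index with a homomorphism to the affine group of a line over a field, whose image is not virtually nilpotent.

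The model case is $BS(1,2)=\Z[1/2]\rtimes\Z$, where a word can be stored in the fractional part of a dyadic rational. In general, the integers are replaced by a cut-and-project set in the sense of Meyer \cite{Mey}.

\begin{proof}[Proof of Proposition \ref{prop:solvable}]
The affine group provided by Groves's theorem is finitely generated and not virtually abelian. So it contains a nontrivial translation and an element whose multiplier is not a root of unity. After a change of coordinates, these generate $O\rtimes\Z$, where $O$ is the ring generated by $\mu^{\pm1}$ and $\mu$ is not a root of unity. If $\mu$ is transcendental in characteristic zero, we reduce modulo $2$. Thus $G$ has a subquotient
\[ H=O\rtimes\Z,\]
where the fraction field $k$ of $O$ is a number field $\mathbb Q(\mu)$ or a rational function field $\mathbb F_p(\mu)$.

We identify $H$ with $O\times\Z$ so that right multiplication by its two generators is given by
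\[ (\xi,n)\mapsto(\xi+1,n)\qquad\text{and}\qquad(\xi,n)\mapsto(\mu\xi,n+1).\]
Distances in $H$ refer to the corresponding word metric. We will show that for every $M\geq1$ there are sets $A_w\subseteq H$ such that:
\begin{enumerate}
\item[(i)] $A_\emptyset$ is syndetic;
\item[(ii)] each point of $A_w$ is within distance $C_0M$ of both $A_{w0}$ and $A_{w1}$;
\item[(iii)] $A_w$ and $A_{w'}$ are at distance more than $4M$ when $w\neq w'$.
\end{enumerate}
Here and below, $C_0,C_1,C_2$ do not depend on $M$.

Let $\mathcal S$ consist of the archimedean places of $k$ and the places where $|\mu|\neq1$. By Kronecker's theorem and the product formula, there is $v\in\mathcal S$ with $|\mu|_v<1$. The ring of $\mathcal S$-integers is the integral closure of $O$ and is a finite $O$-module. So $O$ contains a nonzero ideal of this ring and has finite index in it. Hence the diagonal copy of $O$ is cocompact in $k_v\times k'$, where $k'=\prod_{u\in\mathcal S\setminus\{v\}}k_u$.

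Choose bounded symmetric open sets $Q_v\subseteq k_v$ and $Q'\subseteq k'$ with $O+(Q_v\times Q')=k_v\times k'$. Let $\Delta$ be the set of elements of $O$ whose image in $k'$ lies in $Q'$. Applying the covering property to $k_v\times\{0\}$ gives
\begin{equation}\label{eq:dense}
\Delta+Q_v=k_v.
\end{equation}
Finitely many $O$-translates of $Q'$ cover $\mu Q'$. So there is a finite $E\subseteq O$ with
\begin{equation}\label{eq:invariant}
\mu\Delta\subseteq\Delta+E.
\end{equation}

Suppose that $(\xi,n)$ and $(\xi',n)$ are at distance at most $4M$, and let $\delta,\delta'\in\Delta$. Then $\xi'-\xi$ is a sum of at most $4M$ terms $\pm\mu^i$ with $|i|\leq4M$. So the element
\[ \zeta=(\xi'-\delta')-(\xi-\delta)\]
satisfies $|\zeta|_u\leq C_1^M$ for $u\in\mathcal S\setminus\{v\}$, and $|\zeta|_u\leq1$ for $u\notin\mathcal S$. By the product formula,
\begin{equation}\label{eq:gap}
\zeta=0\quad\text{or}\quad|\zeta|_v\geq C_2^{-M}.
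\end{equation}

Let $s>M$ be the least integer such that $\varepsilon=|\mu|_v^s$ satisfies $\varepsilon<1/10$ and $4\varepsilon<C_2^{-M}$. Then $s$ is bounded by a constant multiple of $M$. Let
\[ I=\{y\in k_v:|y|_v<2\varepsilon\},\qquad\psi_i(y)=\mu^{4s}y+\mu^{(i+1)s}\quad(i=0,1,2).\]
For $y\in I$, the number $|\psi_i(y)|_v$ is within $2\varepsilon^5$ of $\varepsilon^{i+1}$. So the $\psi_i$ are injections $I\to I$ with disjoint ranges. It follows that the sets $I_\emptyset=\psi_2(I)$ and $I_{wi}=\psi_i(I_w)$, for $w\in\words$ and $i=0,1$, are pairwise disjoint. Define
\[ A_w=\{(\xi,n)\in H:\ 4s\mid n\text{ and }\xi\in\Delta+I_w\text{ in }k_v\}.\]

For (i), fewer than $4s$ steps take any point to some $(\xi,n)$ with $4s\mid n$. By \eqref{eq:dense}, $\xi=\delta+y$ with $\delta\in\Delta$ and $y\in O\cap Q_v$. The set $O\cap Q_v$ is totally bounded in $k_v$, and $I_\emptyset$ is an open ball centered at $\mu^{3s}\in O$. So adding one of finitely many fixed elements of $O$ moves $y$ into $I_\emptyset$.

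For (ii), let $(\delta+y,n)\in A_w$ with $\delta\in\Delta$ and $y\in I_w$. By \eqref{eq:invariant}, multiplying by $\mu$ and subtracting an element of $E$ leads to $(\delta'+\mu y,n+1)$ with $\delta'\in\Delta$. Do this $4s$ times and then add $\mu^{(i+1)s}$. We arrive in $A_{wi}$, and the number of steps is bounded by a constant multiple of $s$.

For (iii), suppose that $(\xi,n)\in A_w$ and $(\xi',n')\in A_{w'}$ are at distance at most $4M$. Since $4s>4M$, we have $n=n'$. Choose $\delta,\delta'\in\Delta$ with $\xi-\delta\in I_w$ and $\xi'-\delta'\in I_{w'}$. Then $|\zeta|_v<4\varepsilon$, so $\zeta=0$ by \eqref{eq:gap}. Thus $I_w$ meets $I_{w'}$, and $w=w'$.

It remains to pass from $H$ to $G$. Let $G_0\leq G$ be generated by lifts of the two generators of $H$. Give each left coset of $G_0$ the resulting word metric, with distinct cosets at infinite distance. Pull the sets $A_w$ back to $G_0$ and copy them to every left coset using a set of representatives. Properties (i)--(iii) persist. Now replace each set by a maximal subset whose points are at mutual distance more than $4M$. This preserves (i) and (iii), and increases the distance in (ii) by at most $4M$.

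The resulting sets satisfy conditions (1)--(3) of Definition \ref{defn:branching}, where $P$ and $K$ are the balls in $G_0$ of radii $M$ and $(C_0+4)M$. The case $M=1$ shows that $G_0$ has exponential growth. So $|P|$ grows exponentially with $M$, while $\log_2|K|$ grows at most linearly. Hence condition (4) holds for large $M$.
\end{proof}

\end{document}
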